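# Conditional Disclosure of Secrets with Polynomial Communication

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every predicate on $n$ bits has a classical conditional disclosure of secrets protocol with perfect correctness, perfect privacy, and $n^{O(1)}$ bits of communication and randomness. This holds for any number of parties. The best previous bound was $2^{O(\log^2 n)}$, and polynomial cost was known only with quantum messages. As a consequence, almost every monotone access structure has a secret-sharing scheme with polynomial-size shares.

## 1. Introduction

In *conditional disclosure of secrets* (CDS), introduced by Gertner, Ishai, Kushilevitz and Malkin [2], several parties hold parts of an input to a predicate. One of them also holds a secret bit $s$. They share uniformly random bits, and each sends one message to a referee. The referee knows the whole input, but not $s$ or the random bits. The protocol is *perfect* if:

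- whenever the predicate is 1, the input and the messages determine $s$;
- whenever the predicate is 0, the messages have the same joint distribution for $s=0$ and $s=1$.

It does not matter which party holds $s$: the parties can disclose a shared random bit, which the holder of $s$ uses as a one-time pad.

Li and Sun [1] study the best rate of linear schemes for a fixed predicate and long secrets. As they recall, the original question of the subject concerns one-bit secrets: **how much communication does the worst predicate on $n$-bit inputs require?** We answer this question up to a polynomial.

### Previous results

The following upper bounds hold for arbitrary two-party predicates with $n$-bit inputs.

| Communication | Source |
|---|---|
| $O(2^{n/2})$ | Beimel, Ishai, Kumaresan and Kushilevitz [3]; Gay, Kerenidis and Wee [4] |
| $2^{O(\sqrt{n\log n})}$ | Liu, Vaikuntanathan and Wee [6]; see [7] for many parties |
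| $2^{O(\log^2 n)}$ | [8] (December 2026), through private simultaneous messages |
| polynomial, with quantum messages | [9] (December 2026) |
| **polynomial, classical and perfect** | **this paper** |

Linear schemes need $2^{\Omega(n)}$ bits in the worst case [4, 5]. For general perfect schemes the best lower bounds are $\Omega(n)$ [10]. Applebaum and Arkis [11] obtain constant rate for every predicate, but their secrets have length doubly exponential in $n$.

### New results

We treat the universal predicate. A party called Alice holds the secret and the truth table of a function $f:\{0,1\}^n\to\{0,1\}$. Each of $n$ further parties holds one bit of $y\in\{0,1\}^n$. The predicate is $f(y)$.

**Theorem 1.** *The universal predicate has a perfect CDS protocol with $O(n^{20})$ bits of communication and randomness.*

Merging parties gives two special cases.

- Every predicate on $n$ bits, divided in any way among any number of parties, has a perfect protocol of cost $O(n^{20})$.
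- Every two-party predicate $P$ on $X\times Y$ has a perfect protocol of cost $O(\log^{20}|Y|)$. Here Alice uses the table $P(x,\cdot)$.

**Theorem 2.** *The following access structures have perfect secret-sharing schemes for a one-bit secret with the stated share sizes.*

1. *Let $w\ge0$. If an $n$-party access structure satisfies $|Y|\le |X|+w$ for all authorized $X$ and unauthorized $Y$, then $n^{O(w+1)}$ bits suffice. In particular, every slice access structure has polynomial-size shares.*
2. *For a $1-o(1)$ fraction of all monotone access structures on $n$ parties, $n^{O(1)}$ bits suffice.*
3. *For every forbidden-graph access structure on $N$ parties, $O(\log^{21}N)$ bits suffice.*

In a *slice* structure there is a $k$ such that all sets larger than $k$ are authorized and all sets smaller than $k$ are not. In a *forbidden-graph* structure the authorized sets are the edges of a graph and all sets of size at least three.

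The corresponding bounds based on [6, 7] are $2^{\tilde O(\sqrt n)}$ for slices and for almost all structures [13, 14], and $2^{\tilde O(\sqrt{\log N})}$ for forbidden graphs [6]. Using [8] in place of Theorem 1 would give bounds quasipolynomial in $n$ and in $\log N$, respectively.

### Outline and credits

The proof has two main steps.

**Step 1 (Sections 2 and 3).** We write $f(y)$ as a sum of $T=O(\log n)$ values. Each value is computed from a short query that is individually independent of $y$. This is a private information retrieval (PIR) scheme [12] for a database of size $N=2^n$, with $O(\log\log N)$ servers and polylogarithmic communication.

**Step 2 (Section 4).** We turn this scheme into CDS with overhead $2^{O(T)}\operatorname{poly}(n)$. Alice plays one randomly chosen server. The referee sees all the queries but is not told which one is hers. We arrange that the referee's uncertainty about her choice is larger, by $2^{-O(T)}$ bits, when $f(y)=0$. Hashing turns that uncertainty into a key.

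Section 5 removes all errors and distributes the computation among the parties. Section 6 proves Theorem 2.

The connection between PIR and CDS is due to [6], where two-server PIR is used. Lemma 3 is a standard argument in the style of Smolensky [15]. Amplifying an entropy gap by hashing is standard in key agreement and statistical zero knowledge [16, 17]. Lemma 10 is classical [19, 20].

The paper [8] also announces improved PIR schemes and locally decodable codes. We have not been able to compare those with Step 1, so we claim no priority for that step. Nothing below relies on [8] or [9].

**Notation.** We write $[n]=\{1,\dots,n\}$, and $\log$ has base 2. "Distance" means total variation distance. In Sections 2–4 we represent the input bits by $\pm1\in\mathbb F_3$ and put $y^S=\prod_{i\in S}y_i$. Every function $\{\pm1\}^n\to\mathbb F_3$ is a unique linear combination of the $y^S$. Its degree is the largest $|S|$ that occurs.

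## 2. A lemma on star forests

**Lemma 3.** *Let $m\ge 2k+1$. If a polynomial $Q$ over $\mathbb F_3$ of degree at most $k$ vanishes at all odd-weight points of $\{0,1\}^m$, then it vanishes on $\{0,1\}^m$.*

*Proof.* Write $Q(x)$ as a multilinear polynomial in the variables $\sigma_i=1-2x_i\in\{\pm1\}$. The hypothesis says that $Q=Q\cdot\sigma_1\cdots\sigma_m$ as functions. After reduction by $\sigma_i^2=1$, every monomial on the left has degree at most $k$, and every monomial on the right has degree at least $m-k>k$. So both sides are zero. ∎

Consider graphs on the vertex set $\{0,1,\dots,d\}$, identified with their edge sets. Put

$$\partial H=\{i\in[d]:\ i\text{ has odd degree in }H\}.$$

Vertex 0 is never counted in $\partial H$. Call $H$ *good* if every edge of $H$ has an endpoint in $[d]$ of degree one.

Subgraphs of good graphs are good. Distinct edges have distinct degree-one endpoints, so

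$$|\partial H|\ge |H|\qquad\text{for every good }H. \tag{1}$$

Let $\mathcal H$ be the set of good graphs with $\partial H=[d]$. For a polynomial $P$ with one variable for each possible edge, let $P(H)$ be its value at the 0/1 indicator vector of $H$.

**Lemma 4.** *Let $d\ge 7k+1$. If $P$ is a polynomial over $\mathbb F_3$ of degree at most $k$ that vanishes on $\mathcal H$, then $P(\emptyset)=0$.*

*Proof.* We first prove the following claim by induction on $d-|\partial H|$:

$$P(H)=0\quad\text{for every good }H\text{ with }|H|\ge 6k+1. \tag{2}$$

If $\partial H=[d]$, this is the hypothesis. Otherwise fix $j\in[d]\setminus\partial H$.

For each edge of $H$, choose an endpoint in $[d]$ of degree one and call it the edge's *leaf*. Call the other endpoint its *centre*. No vertex is both a leaf and a centre. Neither 0 nor $j$ is a leaf, the latter because it has even degree. We define local changes to $H$, called *switches*, separately for each centre $c$.

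- If $c\in\{0,j\}$, each edge $\{a,c\}$ gives one switch. It reattaches $a$ to the other vertex of $\{0,j\}$.
- If $c\notin\{0,j\}$ has at least two leaves, group its leaves into disjoint pairs, leaving at most one over. Each pair $a,a'$ gives one switch. It replaces $\{a,c\},\{a',c\}$ by $\{a,j\},\{a',0\}$.
- If $c\notin\{0,j\}$ has exactly one leaf $a$, there is one switch. It replaces the isolated edge $\{a,c\}$ by $\{a,j\},\{c,0\}$.

A centre with $e$ edges gives at least $e/3$ switches. So the total number of switches is some $m\ge 2k+1$.

Different switches remove and add disjoint sets of edges, and no added edge belongs to $H$. For $x\in\{0,1\}^m$, let $H_x$ be the graph obtained by applying the switches selected by $x$. The indicator vector of $H_x$ is an affine function of $x$. Hence $Q(x)=P(H_x)$ has degree at most $k$.

Every $H_x$ is good, because all the old leaves still have degree one, as does the vertex $c$ in a switch of the third kind. Also $|H_x|\ge|H|$. Finally, each switch changes the parity of the degree of $j$ and of no other vertex in $[d]$.

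Thus $\partial H_x=\partial H\cup\{j\}$ whenever $x$ has odd weight, and then $Q(x)=0$ by induction. Lemma 3 gives $P(H)=Q(0)=0$. This proves (2).

Now restrict $P$ to subgraphs of the star $\{\{0,i\}:i\in[d]\}$, all of which are good. Write the restriction as a multilinear polynomial in variables indicating the *absent* edges. It has degree at most $k$. Since $d-k\ge6k+1$, claim (2) shows that it vanishes at all points of weight at most $k$. It is therefore the zero polynomial: an inclusion-minimal monomial with nonzero coefficient would give a nonzero value at such a point. In particular, $P(\emptyset)=0$. ∎

## 3. A sum of logarithmically many oblivious values

Let $E$ be the set of unordered pairs from $\{0,1,\dots,n\}$. Put $y_0=1$ and define

$$u(y)=(y_iy_j)_{\{i,j\}\in E}\in\mathbb F_3^E.$$

The next proposition says that one function of the masked vector $r+u(y)$ computes any polynomial in $y$, up to a remainder whose degree is smaller by a constant factor.

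**Proposition 5.** *For every $g:\{\pm1\}^n\to\mathbb F_3$ there is a function $F_g:\mathbb F_3^E\to\mathbb F_3$ such that, for every fixed $r\in\mathbb F_3^E$, the function*

$$y\longmapsto g(y)-F_g(r+u(y))$$

*has degree at most $\frac67\deg g$, and is zero if $g$ is constant.*

*Proof.* For constant $g$, take $F_g=g$. By linearity and relabelling, it remains to treat $g=y^{[d]}$ with $d\ge1$. Put $k=\lfloor (d-1)/7\rfloor$, so that $d\ge 7k+1$ and $k+1\ge d/7$.

Associate with each graph $H$ the vector $(\mathbf 1[G\subseteq H])_{|G|\le k}$. Linear functionals of this vector are exactly the polynomials of degree at most $k$ evaluated at $H$. By Lemma 4 and linear duality, the vector of the empty graph lies in the span of the vectors of the graphs in $\mathcal H$. So there are $c_H\in\mathbb F_3$ such that the sums

$$C(G)=\sum_{H\in\mathcal H,\ H\supseteq G}c_H$$

satisfy $C(\emptyset)=1$ and $C(G)=0$ for $1\le|G|\le k$. Define

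$$F_g(z)=\sum_{H\in\mathcal H}c_H\prod_{e\in H}z_e .$$

If $G\subseteq H\in\mathcal H$, then $y_i^2=1$ gives

$$\prod_{e\in H\setminus G}u(y)_e=y^{\partial(H\setminus G)}=y^{[d]\setminus\partial G}.$$

This does not depend on $H$. Expanding the products in $F_g$ therefore gives

$$F_g(r+u(y))=\sum_G C(G)\Big(\prod_{e\in G}r_e\Big)\,y^{[d]\setminus\partial G}.$$

The term $G=\emptyset$ is $y^{[d]}$. In every other nonzero term, $G$ is good and has at least $k+1$ edges. By (1), such a term has degree at most $d-k-1\le 6d/7$ in $y$. ∎

Fix a choice of $F_g$ for every $g$. From now on, let $T$ be the least even integer greater than $1+\log_{7/6}n$. Then $T\ge2$ and

$$9^T=O(n^{\log_{7/6}9})=O(n^{14.26}). \tag{3}$$

Let $V=(\mathbb F_3^E)^T$. For $t\in[T]$, let $v_t(y)\in V$ equal $u(y)$ in block $t$ and zero in all other blocks.

**Proposition 6.** *For every $f:\{\pm1\}^n\to\mathbb F_3$ there are functions $A_1,\dots,A_T:V\to\mathbb F_3$ such that*

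$$f(y)=\sum_{t=1}^T A_t\big(r+v_t(y)\big)\qquad\text{for all }y\text{ and all }r\in V. \tag{4}$$

*Proof.* Given $r=(r_1,\dots,r_T)$, define $g_0=f$ and

$$g_t(y)=g_{t-1}(y)-F_{g_{t-1}}(r_t+u(y)).$$

The function $g_t$ is determined by $f$ and $r_1,\dots,r_t$. By Proposition 5, its degree is at most $(6/7)^tn$. Hence $g_{T-1}$ is constant and $g_T=0$. Telescoping gives

$$f(y)=\sum_{t=1}^T F_{g_{t-1}}(r_t+u(y)).$$

Define $A_t(q)=F_{g_{t-1}}(q_t)$, where $g_{t-1}$ is computed from the first $t-1$ blocks of $q$. For $q=r+v_t(y)$, those blocks are $r_1,\dots,r_{t-1}$, and $q_t=r_t+u(y)$. This proves (4). ∎

For uniform $r$, each query $r+v_t(y)$ is uniform. So (4) is a $T$-server PIR scheme with queries of $O(n^2\log n)$ bits and answers in $\mathbb F_3$.

## 4. From the sum to conditional disclosure

Fix $f$ with values in $\{0,1\}\subset\mathbb F_3$, and fix functions $A_t$ as in (4). In this section we describe what the referee should see. Section 5 shows how the parties reveal exactly that.

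### 4.1 An entropy gap

In one *trial*, Alice chooses independently and uniformly

$$t\in[T],\qquad q\in V,\qquad \varepsilon\in\Big\{\varepsilon\in\mathbb F_3^T:\sum_i\varepsilon_i=0\Big\}.$$

She sets $\tau=*$ if $A_t(q)+\varepsilon_t=0$, and $\tau=t$ otherwise. None of this requires knowledge of $y$. The referee's view of the trial is

$$W=(r,\varepsilon,\tau),\qquad\text{where } r=q-v_t(y).$$

**Lemma 7.** *For each fixed $y$, the conditional distribution of $t$ given $W$ is uniform on a set $L(W)$ that the referee can compute. Moreover,*

$$\mathbb E\log|L(W)|=\mu_{f(y)},$$

*where $\mu_0,\mu_1$ depend only on $T$ and satisfy*

$$\mu_0-\mu_1\ge\gamma:=\frac1{T^2\,3^T}.$$

*Proof.* Since $q$ is uniform, the variables $t,r,\varepsilon$ are independent. The referee can compute

$$b_i=A_i(r+v_i(y))+\varepsilon_i\qquad(i\in[T]).$$

The vector $b$ is a function of $(r,\varepsilon)$, so it is independent of $t$. By (4), it is uniform among the $3^{T-1}$ vectors with coordinate sum $f(y)$.

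Let $Z=\{i:b_i=0\}$. Since $q=r+v_t(y)$, we have $\tau=*$ exactly when $t\in Z$. Given $W$, the index $t$ is therefore uniform on $L(W)=Z$ if $\tau=*$, and on $L(W)=\{\tau\}$ otherwise. With the convention $0\log0=0$,

$$\mathbb E\log|L(W)|=\frac1T\,\mathbb E\big[\,|Z|\log|Z|\,\big].$$

This depends only on $T$ and $f(y)$, and defines $\mu_{f(y)}$.

Let $N_m(\sigma)$ be the number of vectors in $\{\pm1\}^m$ with sum $\sigma\in\mathbb F_3$. By symmetry $N_m(1)=N_m(-1)$, so

$$N_{m+1}(0)=2N_m(1),\qquad N_{m+1}(1)=N_m(0)+N_m(1).$$

It follows that $N_m(0)-N_m(1)=(-1)^m$. Exactly $\binom Tk N_{T-k}(\sigma)$ vectors $b$ have $k$ zeros and sum $\sigma$. Hence

$$\mu_0-\mu_1=\frac{1}{T\,3^{T-1}\ln2}\sum_{k=0}^T(-1)^{T-k}\binom Tk\,k\ln k. \tag{5}$$

Integration by parts and Frullani's integral give

$$k\ln k=\int_0^\infty\frac{e^{-kx}-1+k(1-e^{-x})}{x^2}\,dx,$$

and this also holds for $k=0$. Since $T\ge2$, the alternating sum in (5) annihilates the part of the numerator that is affine in $k$. Since $T$ is even, the sum equals

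$$\int_0^\infty\frac{(1-e^{-x})^T}{x^2}\,dx\ \ge\ (1-Te^{-T})\int_T^\infty\frac{dx}{x^2}\ \ge\ \frac1{2T}.$$

Substituting into (5) gives $\mu_0-\mu_1\ge\gamma$. ∎

### 4.2 Amplifying the gap

We use the leftover hash lemma [18] in the following form. Let $h$ be a random function with $j$ output bits such that any two distinct inputs collide with probability at most $2^{-j}$. If $X$ is independent of $h$ and uniform on a set $L$, then $(h,h(X))$ is within distance $\frac12\sqrt{2^j/|L|}$ of $(h,U)$, where $U$ is an independent uniform string.

**Proposition 8.** *There are $\Lambda,B=O(n^{18})$ such that, for every $f$, there is a map $\mathrm{Enc}(y,s;\rho)\in\{0,1\}^\Lambda$ with the following properties. Here $\rho$ is uniform in $\{0,1\}^B$ and $\delta=2^{-2n-3}$.*

1. *If $f(y)=1$, a deterministic decoder depending on $(f,y)$ recovers $s$ with error probability at most $\delta$, for each $s$.*
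2. *If $f(y)=0$, the output distributions for $s=0$ and $s=1$ are within distance $\delta$.*
3. *For fixed $f,s,\rho$, each output bit depends on at most two bits of $y$. Their positions depend only on the position of the output bit.*

*Proof.* Put

$$\kappa=2n+6,\qquad M=\frac{8\kappa T^2}{\gamma^2},\qquad \ell=\Big\lceil \frac{M(\mu_0+\mu_1)}2\Big\rceil.$$

Run $M$ independent trials, with indices $\mathbf t=(t_1,\dots,t_M)$ and views $\mathbf W=(W_1,\dots,W_M)$.

Encode $\mathbf t$ injectively as an element of the field $\mathbb F_{2^{MT}}$, and choose a uniform element $a$ of this field. Let $h(\mathbf t)$ be the first $\ell$ bits of the product $a\mathbf t$, and let $h'(\mathbf t)$ be the next bit. There are enough bits because $\ell+1\le M\log T+2\le MT$. Distinct inputs collide under $h$ with probability $2^{-\ell}$, and under $(h,h')$ with probability $2^{-\ell-1}$. The encoding is

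$$\big(\mathbf W,\ a,\ h(\mathbf t),\ h'(\mathbf t)\oplus s\big).$$

Given $\mathbf W$, the vector $\mathbf t$ is uniform on $L=\prod_i L(W_i)$. The quantity $\log|L|$ is a sum of $M$ independent variables in $[0,T]$, each with mean $\mu_{f(y)}$. Call $\mathbf W$ *typical* if

$$\big|\log|L|-M\mu_{f(y)}\big|\le M\gamma/4.$$

By Hoeffding's inequality, $\mathbf W$ is atypical with probability at most $2\exp(-M\gamma^2/(8T^2))\le2\cdot2^{-\kappa}$. Note also that $M\gamma/4\ge2\kappa$.

*Correctness.* Suppose $f(y)=1$ and $\mathbf W$ is typical. Lemma 7 gives $\log|L|\le\ell-2\kappa$. So, except with probability $2^{-2\kappa}$, no other element of $L$ has hash value $h(\mathbf t)$. The decoder then finds $\mathbf t$ and recovers $s$. The total error is at most $3\cdot 2^{-\kappa}$.

*Privacy.* Suppose $f(y)=0$ and $\mathbf W$ is typical. Lemma 7 gives $\log|L|\ge\ell-1+2\kappa$. Conditionally on $\mathbf W$, the leftover hash lemma shows that $(a,h(\mathbf t),h'(\mathbf t))$ is within distance $2^{-\kappa}$ of uniform. Including the atypical case, the encodings of the two secrets are within distance $4\cdot2^{-\kappa}$.

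*Locality.* Write each element of $\mathbb F_3$ as two bits. Once Alice's choices are fixed, the only parts of the output that depend on $y$ are the vectors $r=q-v_t(y)$. In any block, the coordinate indexed by $\{i,j\}$ depends only on $y_i$ and $y_j$.

*Size.* By (3), the output length is

$$\Lambda=O(MTn^2)=O(n^3T^79^T)=O(n^{18}).$$

Alice's choices are uniform on a set of size $2^{O(\Lambda)}$. They can be sampled to within distance $2^{-\kappa}$ from $B=O(\Lambda)$ uniform bits. After this change, both errors are at most $6\cdot2^{-\kappa}\le\delta$. ∎

## 5. Proof of Theorem 1

We now write $y\in\{0,1\}^n$ again.

### 5.1 Perfect correctness

Call a seed $\rho$ *bad* if decoding fails for some $s$ and some $y$ with $f(y)=1$. The fraction of bad seeds is at most $2^{n+1}\delta<1$. Alice knows $f$, so she can recognize a bad seed and replace it by a fixed seed that is not bad. Decoding now never fails.

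Let $P_{y,s}$ be the resulting output distribution. For $f(y)=0$, the distance $\eta_y$ between $P_{y,0}$ and $P_{y,1}$ satisfies

$$\eta_y\le\delta+2\cdot2^{n+1}\delta\le2^{-n}. \tag{6}$$

### 5.2 Perfect privacy

Alice can guess $y$ with probability $2^{-n}$. By (6), this is enough to cancel the remaining distance exactly.

For $f(y)=1$, put $Q_{y,s}=P_{y,s}$. For $f(y)=0$, put

$$Q_{y,s}(\omega)=(2^n-1)\max\{P_{y,1-s}(\omega)-P_{y,s}(\omega),\,0\}+\big(1-(2^n-1)\eta_y\big)\mathbf 1[\omega=0^\Lambda].$$

By (6), this is a probability distribution. All its probabilities are multiples of $2^{-B}$, so it can be sampled exactly from $B$ uniform bits.

Independently of her seed $\rho$, Alice chooses a uniform $y^*\in\{0,1\}^n$ and a sample $\omega^*$ from $Q_{y^*,s}$. The final encoding is

$$\mathrm{Out}=\begin{cases}\omega^*&\text{if }y=y^*,\\ \mathrm{Enc}(y,s;\rho)&\text{otherwise.}\end{cases}$$

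Its distribution is $2^{-n}\big((2^n-1)P_{y,s}+Q_{y,s}\big)$.

If $f(y)=1$, this equals $P_{y,s}$, so decoding is still perfect. If $f(y)=0$, it assigns to $\omega$ the probability

$$2^{-n}\Big((2^n-1)\max\{P_{y,0}(\omega),P_{y,1}(\omega)\}+\big(1-(2^n-1)\eta_y\big)\mathbf 1[\omega=0^\Lambda]\Big),$$

which does not depend on $s$.

### 5.3 Revealing the encoding and nothing else

**Lemma 9.** *Each bit of $\mathrm{Out}$ is computed by a fixed formula of depth $\log n+O(1)$, with binary XOR and AND gates, whose leaves are bits of $y$ or bits known to Alice.*

*Proof.* By Proposition 8(3), bit $j$ of $\mathrm{Enc}(y,s;\rho)$ is a function $\phi_j$ of two bits of $y$ in fixed positions. Alice knows its four-bit truth table. Over $\mathbb F_2$,

$$\mathrm{Out}_j=e\,\omega^*_j+(1+e)\,\phi_j,\qquad e=\prod_{i=1}^n(1+y_i+y_i^*).$$

The table lookup has constant depth, and $e$ has depth $\log n+O(1)$. ∎

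The next lemma is the classical private simultaneous messages protocol for formulas [19]. We include a proof using the gadget of [20].

**Lemma 10.** *Let $\varphi$ be a formula of depth $\Delta$ with binary XOR and AND gates, each of whose leaves is known to some party. Using at most $4^\Delta$ shared random bits, the parties can simultaneously send at most $4^\Delta$ bits in total, such that the messages determine the value of $\varphi$ and their distribution depends only on that value.*

*Proof.* We prove the statement for $\alpha\varphi+\beta$, where $\alpha,\beta\in\mathbb F_2$ are known to the parties but not to the referee. We use induction on the depth. At a leaf, its owner sends $\alpha\varphi+\beta$.

If $\varphi=\varphi_1+\varphi_2$, take a fresh random bit $r$ and recursively reveal

$$\alpha\varphi_1+r,\qquad\alpha\varphi_2+\beta+r.$$

These two bits are uniform subject to having sum $\alpha\varphi+\beta$.

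If $\varphi=\varphi_1\varphi_2$, take fresh random bits $r_1,r_2,r_3$ and recursively reveal

$$m_1=\alpha\varphi_1+r_1,\qquad m_2=\varphi_2+r_2,$$

$$m_3=\alpha r_2\varphi_1+r_3,\qquad m_4=r_1\varphi_2+r_1r_2+r_3+\beta.$$

The triple $(m_1,m_2,m_3)$ is uniform, and $m_1m_2+m_3+m_4=\alpha\varphi+\beta$.

In both cases the revealed bits determine $\alpha\varphi+\beta$, and their joint distribution depends only on it. The recursive calls use independent randomness, so the same holds for the messages. Each gate makes at most four calls and uses at most three new random bits, which gives the stated bounds. ∎

Alice takes her random choices from a separate part of the shared random string. The parties then apply Lemma 10 independently to each bit of $\mathrm{Out}$.

The messages determine $\mathrm{Out}$. Conditionally on all of Alice's choices, their distribution depends only on $\mathrm{Out}$. By Section 5.2, the protocol is therefore perfectly correct and perfectly private. Each of the $O(n^{18})$ bits of $\mathrm{Out}$ costs $O(n^2)$ bits of communication and randomness. This proves Theorem 1. ∎

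## 6. Proof of Theorem 2

Say that a sharing scheme *separates* a pair of set families $(\mathcal X,\mathcal Y)$ if every $X\in\mathcal X$ recovers the secret and every $Y\in\mathcal Y$ learns nothing about it. Its cost is the total length of the shares. If either family is empty, no shares are needed.

The least cost is subadditive in each argument:

- For $\mathcal X_1\cup\mathcal X_2$, share $s$ independently in both schemes.
- For $\mathcal Y_1\cup\mathcal Y_2$, write $s=s_1\oplus s_2$ at random and share one part in each scheme.

**Part 1.** Consider nonempty families on at most $n$ parties such that all sets in $\mathcal X$ have size $a$, all sets in $\mathcal Y$ have size $b$, and no $X\in\mathcal X$ is contained in any $Y\in\mathcal Y$. For $j\ge0$, let $C_j$ be the worst-case cost of separating such a pair when $b-a\le j$.

*If $a>b$*, use Shamir's threshold scheme with threshold $a$.

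*If $a=b$*, we use the standard reduction from slices to CDS (see [13]). Apply Theorem 1 to the indicator function of $\mathcal X$. The dealer samples the shared randomness and computes Alice's message, together with both possible messages $m_i(0),m_i(1)$ of each party $i$. Everyone receives Alice's message. Party $i$ receives $m_i(1)$. The message $m_i(0)$ is shared among the other parties with threshold $a$.

A set of size $a$ holds $a$ shares of $m_i(0)$ if it omits $i$, and only $a-1$ shares if it contains $i$. So it learns exactly the CDS transcript for its own indicator vector. This separates the pair, and shows that $C_0=n^{O(1)}$.

*If $a<b$*, take a polynomial-size AND/OR formula, with negations only at the leaves, that is 1 on inputs of weight $a$ and 0 on inputs of weight $b$. One exists because counting has logarithmic-depth circuits.

Decompose $(\mathcal X,\mathcal Y)$ along this formula, as in Karchmer and Wigderson [21]. At an OR gate, split the first family according to a child that is 1. At an AND gate, split the second family according to a child that is 0. Each leaf receives a pair $(\mathcal X',\mathcal Y')$ such that its literal is 1 on $\mathcal X'$ and 0 on $\mathcal Y'$.

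- At a leaf $x_i$, give the secret to party $i$.
- At a leaf $\neg x_i$, no set in $\mathcal X'$ contains $i$ and every set in $\mathcal Y'$ does. Give party $i$ nothing, and separate $\mathcal X'$ from $\{Y\setminus\{i\}:Y\in\mathcal Y'\}$ on the remaining parties. There is still no containment, and the size difference has dropped by one.

Subadditivity gives $C_j\le n^{O(1)}C_{j-1}$, so $C_w=n^{O(w+1)}$. Finally, split the authorized and unauthorized sets of the access structure by size. This gives at most $(n+1)^2$ pairs, each with $b-a\le w$.

**Part 2.** By Korshunov's theorem [22] (see also [14]), a $1-o(1)$ fraction of monotone access structures have the following property: all sets of size below $n/2-3$ are unauthorized, and all sets of size above $n/2+3$ are authorized. Apply Part 1 with $w=6$.

**Part 3.** This follows the known reduction from forbidden graphs to CDS [3, 6]. Label the vertices by distinct strings of $\lceil\log N\rceil$ bits. For each position $i$, independently write $s=s_i\oplus\alpha_i\oplus\beta_i$ at random, and run a two-party CDS for the adjacency predicate with secret $s_i$.

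A vertex whose $i$-th bit is 0 receives $\alpha_i$ and the first party's message on that vertex. A vertex whose $i$-th bit is 1 receives $\beta_i$ and the second party's message on that vertex. In addition, share $s$ with threshold three.

Adjacent vertices differ in some position, and recover $s$ there. Two nonadjacent vertices learn nothing about $s_i$ in positions where they differ, and lack $\alpha_i$ or $\beta_i$ in positions where they agree. A single vertex lacks a mask in every position. Each share has $O(\log^{21}N)$ bits. ∎

## 7. Concluding remarks

Together with the linear lower bound of [10], Theorem 1 shows that the worst-case communication of perfect CDS is $n^{\Theta(1)}$, whereas for linear schemes it is $2^{\Theta(n)}$. We have not optimized the exponent 20. As usual for arbitrary predicates, we place no bound on local computation.

Our referee uses its knowledge of the input in an essential way. The argument therefore does not make the private simultaneous messages protocol of [8] polynomial. It also leaves open the share size of the *worst* access structure, for which Nir [23] gives the bound $2^{0.496n+o(n)}$. Theorem 2 shows that a superpolynomial lower bound for that problem cannot come from a uniformly random access structure.
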